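\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\bA}{\mathbf A}
\newcommand{\bT}{\mathbf T}
\newcommand{\I}{\mathbf I}
\newcommand{\kk}{\mathbf k}
\newcommand{\KM}{\mathbf K^{\mathrm M}}
\newcommand{\KMW}{\mathbf K^{\mathrm{MW}}}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\CH}{\mathrm{CH}}
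\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\CHW}{\widetilde{\mathrm{CH}}{}}
\newcommand{\Hmot}{H_{\mathrm{mot}}}
\newcommand{\Het}{H_{\text{\'et}}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KQ}{\mathrm{KQ}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\BSL}{\mathrm{BSL}}
\newcommand{\BSp}{\mathrm{BSp}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\chr}{char}

\title[Rank $2$ bundles over smooth affine fourfolds]{On the classification of algebraic vector bundles of rank $2$ over smooth affine fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the algebraic vector bundles of rank $2$ over a smooth affine fourfold $X$ over an algebraically closed field of any characteristic. The bundles with prescribed Chern classes, if there are any, form a torsor under the quotient of $\Hmot^5(X,\Z/2(3))$ by an explicit finite subgroup. This replaces the sufficient conditions for finiteness and uniqueness of Brazelton, Opie and Syed by an exact count. The main step is to show that the Euler class is a complete invariant of oriented bundles of rank $2$, a statement that fails in dimension $5$. Over $\C$, the number of bundles with given Chern classes can be any power of $2$, and it can be infinite.
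\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field and let $X$ be a smooth affine $k$-variety. The purpose of this paper is to compute the set $\V_2(X)$ of isomorphism classes of vector bundles of rank $2$ over $X$ when $X$ has dimension $4$. We do so by determining the image and all fibers of the map
\begin{equation}\label{eq:chern}
(c_1,c_2)\colon \V_2(X)\longrightarrow \CH^1(X)\times\CH^2(X).
\end{equation}

For surfaces, \eqref{eq:chern} is bijective by work of M.~P.~Murthy and R.~G.~Swan \cite{MS}. For threefolds, surjectivity is due to N.~Mohan Kumar and Murthy \cite{MKM}. Injectivity was proved in characteristic not $2$ by A.~Asok and J.~Fasel \cite{AF14}, using F.~Morel's description of vector bundles in $\A^1$-homotopy theory \cite{Morel,AHW1}. Both properties are lost in dimension $4$. Mohan Kumar \cite{MK} found stably trivial bundles of rank $2$ that are not trivial. Asok, Fasel and M.~J.~Hopkins \cite[Theorem 2.2.2]{AFH19} showed that, in characteristic not $2$, the image of \eqref{eq:chern} is cut out by the equation $\mathrm{Sq}^2c_2+c_1c_2=0$.

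T.~Syed \cite{Syed} gave cohomological conditions that force the stably trivial bundles of rank $2$ on a fourfold to be trivial. The strongest result on general fibers that we know of is the main theorem of T.~Brazelton, M.~Opie and Syed \cite{BOS}: if $\chr k\neq2,3$ and both $\Hmot^5(X,\Z/2(3))$ and $\CH^3(X)/2$ are zero (resp.\ finite), then \eqref{eq:chern} is injective (resp.\ has finite fibers).

We compute the fibers with no hypothesis on the fourfold or on the characteristic. The answer involves the Bockstein operation $\Phi$ of the filtration of the Witt sheaf by powers of the fundamental ideal (Section \ref{sec:MW}). It gives homomorphisms
\[
\Phi\colon \CH^2(X)\to\CH^3(X)/2,\qquad \Phi\colon\Hmot^3(X,\Z(2))\to\Hmot^5(X,\Z/2(3)).
\]
If $\chr k\ne2$, both are reduction modulo $2$ followed by the motivic Steenrod square $\mathrm{Sq}^2$; see \cite[Theorem 1.1]{To03} and \cite[\S4.1]{AF15}.

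\begin{theorem}\label{thm:main}
Let $X$ be a smooth affine variety of dimension $4$ over an algebraically closed field, and let $(c_1,c_2)\in\CH^1(X)\times\CH^2(X)$. There is a vector bundle of rank $2$ over $X$ with these Chern classes if and only if $\Phi(c_2)+c_1c_2=0$ in $\CH^3(X)/2$. In that case the group
\[
\Gamma_X(c_1,c_2)=\frac{\Hmot^5(X,\Z/2(3))}{(\Phi+c_1)\,\Hmot^3(X,\Z(2))+c_2\cdot\cO(X)^\times}
\]
acts freely and transitively on the set of isomorphism classes of such bundles.
\end{theorem}

Here $c_1$ and $c_2$ act by cup product, and $\cO(X)^\times=\Hmot^1(X,\Z(1))$. The existence criterion is that of \cite{AFH19}, extended to characteristic $2$. The difference of two bundles in $\Gamma_X(c_1,c_2)$ is an algebraic counterpart of the mod $2$ invariant of M.~Atiyah and E.~Rees \cite{AR}. We deduce necessary and sufficient forms of the criteria in \cite{BOS}.

\begin{theorem}\label{thm:finite}
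Let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item If $\Hmot^5(X,\Z/2(3))$ is finite, every fiber of \eqref{eq:chern} is finite. Otherwise every non-empty fiber is infinite.
\item The map \eqref{eq:chern} is injective if and only if
\[
\Phi+c\colon\Hmot^3(X,\Z(2))\to\Hmot^5(X,\Z/2(3))
\]
is surjective for every $c\in\CH^1(X)$.
\end{enumerate}
\end{theorem}

In particular, no condition on $\CH^3(X)/2$ is needed. Both alternatives in (1) occur.

\begin{example}[see Section \ref{sec:examples}]
Let $k=\C$.
\begin{enumerate}
\item If $F$ is a very general quartic form, then $\C[x_1,\dots,x_4,1/F]$ has exactly one non-free projective module of rank $2$ up to isomorphism.
\item For a suitable polynomial $f$, the ring $\C[x_1,\dots,x_4,1/f]$ has infinitely many pairwise non-isomorphic projective modules of rank $2$. All have zero Chern classes.
\item For each $n\geq1$ there is a smooth affine fourfold for which \eqref{eq:chern} has fibers of each of the cardinalities $1,2,4,\dots,2^n$.
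\end{enumerate}
\end{example}

Theorem \ref{thm:main} rests on a classification of oriented bundles. For a line bundle $\cL$, let $\V_2^{\cL}(X)$ be the set of isomorphism classes of pairs $(\cE,\varphi)$, where $\cE$ has rank $2$ and $\varphi\colon\det\cE\to\cL$ is an isomorphism.

\begin{theorem}\label{thm:euler}
Let $X$ be as in Theorem \ref{thm:main}. For every line bundle $\cL$ over $X$, the Euler class is a bijection
\[
e\colon\V_2^{\cL}(X)\xrightarrow{\ \sim\ }\CHW^2(X,\cL).
\]
\end{theorem}

For $\chr k\ne2,3$, it is shown in \cite{BOS} that $e$ is surjective, and that it is injective if $\CH^3(X)/2=0$. Theorem \ref{thm:euler} does not extend to fivefolds (Proposition \ref{prop:five}).

As in \cite{AF14,BOS}, the proof uses a Postnikov tower. There are three additional ingredients. The first concerns a quotient of $\CH^3(X)/2$ that acts on the lifts at one stage of the tower. In characteristic not $2$, we show that it acts trivially. To do this we compare a differential in Hermitian $K$-theory with a Bloch--Ogus differential, which is surjective because $\Het^6(X,\Z/2)=0$. The comparison passes through the mod $2$ Moore spectrum. Second, in characteristic $2$ the acting group is itself zero. For this we rely on the preprints of B.~Calm\`es, Y.~Harpaz and D.~Nardin \cite{CHN} and of M.~Schlichting \cite{Sch25}. Third, we prove a vanishing theorem (Proposition \ref{prop:vanish}) that needs only rational information about the coefficient sheaf. It develops divisibility arguments from \cite{AF14,Fasel,BOS}, and it gives the vanishing of $H^4(X,\pi_3^{\A^1}(\A^2\setminus0)(\cL))$ proved in \cite{BOS} in every characteristic.

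\subsection{Conventions}
\begin{itemize}
\item The field $k$ is algebraically closed, and varieties are irreducible.
\item Sheaves and unlabelled cohomology groups refer to the Nisnevich topology. The small Nisnevich site of $X$ is $X_{\mathrm{Nis}}$. Sheaves on smooth $k$-schemes are evaluated on field extensions of $k$ by passing to colimits.
\item We put $\Ch^i=\CH^i/2$ and $\kk_n=\KM_n/2$.
\item For a motivic spectrum $E$, we write $\bpi_{p,q}E$ for the sheaf associated with $U\mapsto[\Sigma^{p,q}U_+,E]$.
\end{itemize}

\section{Background and tools}

In this section $X$ is a smooth $k$-variety of dimension $d$ and $\cL$ is a line bundle over $X$.

\subsection{Strictly $\A^1$-invariant sheaves and their twists}\label{sec:sheaves}
We use the following results from \cite{Morel}. Strictly $\A^1$-invariant sheaves form an abelian subcategory of the category of sheaves on smooth $k$-schemes, and contraction $\bA\mapsto\bA_{-1}$ is exact on it. A section of such a sheaf over a smooth variety is determined by its value at the generic point. For $n\geq1$, the group $\KMW_n(F)$ of a field is generated by symbols $[u_1]\cdots[u_n]$, and
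\begin{equation}\label{eq:free}
\Hom(\KMW_n,\bA)=\{\text{pointed maps }\Gm^{\wedge n}\to\bA\}=\bA_{-n}(k)
\end{equation}
by \cite[Theorem 3.37]{Morel}. We write $f_a\colon\KMW_n\to\bA$ for the morphism corresponding to $a\in\bA_{-n}(k)$.

If $\Gm$ acts on $\bA$, regluing $\bA|_X$ along the transition functions of $\cL$ gives a sheaf $\bA(\cL)$ on $X_{\mathrm{Nis}}$. More generally, let $\mathcal F$ be a sheaf on $X_{\mathrm{Nis}}$ that is Zariski locally isomorphic to $\bA|_X$. By \cite[Chapter 5]{Morel}, its cohomology is computed by the Rost--Schmid complex, whose terms are
\begin{equation}\label{eq:RS}
C^i(X,\mathcal F)=\bigoplus_{x\in X^{(i)}}H^i_x(X,\mathcal F)\cong\bigoplus_{x\in X^{(i)}}\bA_{-i}(k(x)).
\end{equation}
This complex is functorial in $\mathcal F$. The isomorphism on the right depends on a choice of local parameters at each $x$ and of an identification of $\mathcal F$ with $\bA$ near $x$. Given these choices, it is natural in $\bA$. In particular, $H^i(X,\mathcal F)=0$ for $i\geq n$ if $\bA_{-n}=0$.

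\subsection{Milnor--Witt $K$-theory and the operation $\Phi$}\label{sec:MW}
Let $\I^n$ be the $n$-th power of the fundamental ideal in the Witt sheaf of symmetric bilinear forms. The rule $[u]\mapsto\langle u\rangle-1$ gives a diagram with exact rows
\begin{equation}\label{eq:MW}
\begin{CD}
0@>>>\I^{n+1}@>>>\KMW_n@>>>\KM_n@>>>0\\
@.@|@VVV@VVV\\
0@>>>\I^{n+1}@>>>\I^n@>>>\kk_n@>>>0.
\end{CD}
\end{equation}
See \cite[Chapter 3]{Morel}, and \cite{Kato,Carlier} for characteristic $2$. A unit $t$ acts on the diagram by multiplication by $\langle t\rangle$, and the action on the right column is trivial. By definition, $\CHW^n(X,\cL)=H^n(X,\KMW_n(\cL))$.

A field $F$ of transcendence degree at most $d$ over $k$ is a $C_d$-field, so $\I^{d+1}(F)=0$. Also $\KM_{d+1}(F)$ is divisible. For primes $\ell\neq\chr k$ this follows from the norm residue theorem \cite{Voe}, and for $p=\chr k$ from the inclusion $\KM_{d+1}(F)/p\subset\Omega_F^{d+1}=0$ of \cite{BK}. Hence, for all $N\geq1$,
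\begin{equation}\label{eq:small}
\I^{d}(\cL)=\kk_d,\qquad\KMW_d=\KM_d,\qquad\KMW_{d+1}/N=0\qquad\text{on }X_{\mathrm{Nis}}.
\end{equation}

The lower row of \eqref{eq:MW} defines an operation
\[
\Phi_{\cL}\colon H^i(X,\kk_n)\xrightarrow{\ \partial\ }H^{i+1}(X,\I^{n+1}(\cL))\longrightarrow H^{i+1}(X,\kk_{n+1}),
\]
and $\Phi_{\cL}\circ\Phi_{\cL}=0$ by exactness. We put $\Phi=\Phi_{\cO}$. We apply these operations to classes in $H^i(X,\KM_n)$ after reducing modulo $2$. Part (1) of the next lemma is \cite[Theorem 3.4.1]{AF15}; we give an argument that includes characteristic $2$.

\begin{lemma}\label{lem:Phi}
Let $x\in H^i(X,\kk_n)$. Then:
\begin{enumerate}
\item $\Phi_{\cL}(x)=\Phi(x)+c_1(\cL)x$;
\item $\Phi(\{u\}x)=\{u\}\Phi(x)$ for $u\in\cO(X)^\times$;
\item $\Phi(c)=c^2$ for $c\in\Ch^1(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Phi_{\cL}$ is the connecting homomorphism of
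\[
0\to\kk_{n+1}\to(\I^n/\I^{n+2})(\cL)\to\kk_n\to0.
\]
For a section $y$ of $\I^n/\I^{n+2}$ with image $\bar y$ in $\kk_n$, we have $\langle t\rangle y=y+\{t\}\bar y$. So twisting changes the class of the extension by the image of $[\cL]$ under
\[
H^1(X,\Gm)\to H^1(X,\mathcal Hom(\kk_n,\kk_{n+1}))\to\mathrm{Ext}^1(\kk_n,\kk_{n+1}).
\]
This is (1). Multiplication by $\langle u\rangle-1$ maps the extension for $n$ to the one for $n+1$, which gives (2). For (3), write $c=c_1(\cL)$. Since $\Phi(1)=0$, part (1) gives $0=\Phi_{\cL}\Phi_{\cL}(1)=\Phi_{\cL}(c)=\Phi(c)+c^2$.
\end{proof}

Let $m\geq0$. For $q<n$, the $q$-th cohomology sheaf of the motivic complex $\Z/m(n)$ has zero $n$-fold contraction, so it has no cohomology in degrees $\geq n$. The hypercohomology spectral sequence therefore gives
\begin{equation}\label{eq:mot}
\Hmot^{2n-1}(X,\Z/m(n))=H^{n-1}(X,\KM_n/m).
\end{equation}
We also have $\CH^n(X)/m=H^n(X,\KM_n/m)$. These identifications define the two maps $\Phi$ of the introduction.

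\subsection{Hermitian $K$-theory}
Let $\GW^{[n]}(U,\cL)$ be the $n$-th shifted Grothendieck--Witt spectrum of $U$ with coefficients in $\cL$ \cite{Sch17}. In characteristic $2$ we use the symmetric theory of \cite{CHN}. There is a motivic ring spectrum $\KQ$ such that $\Sigma^{2n,n}\KQ$ represents $\GW^{[n]}$ on smooth schemes \cite{Hor,CHN}. Thus $\bpi_{p,q}\KQ(F)=\GW^{[-q]}_{p-2q}(F)$ for a field $F$. The forgetful and hyperbolic maps form fiber sequences $\GW^{[n-1]}\to K\to\GW^{[n]}$.

When $\chr k\ne2$, we also use two further facts. The first is the Wood cofiber sequence \cite{RO}
\begin{equation}\label{eq:wood}
\Sigma^{1,1}\KQ\xrightarrow{\ \eta\ }\KQ\xrightarrow{\ f\ }\KGL,
\end{equation}
where $f$ is the forgetful map. The second is that the determinant and the spinor norm identify $\GW_1^{[0]}(F)$ with $\{\pm1\}\times F^\times/2$ \cite{Bass}.

\begin{lemma}\label{lem:KSp}
For $i\geq2$, the natural map $\pi_i^{\A^1}(\BSp)\to\bpi_{i,0}(\Sigma^{4,2}\KQ)$ is an isomorphism. The sheaf $\pi_3^{\A^1}(\BSp)_{-3}=\bpi_{2,1}\KQ$ is zero if $\chr k=2$. Otherwise it is the constant sheaf $\Z/2$, generated by the hyperbolic image of $1\in K_0$.
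\end{lemma}

\begin{proof}
For regular rings of finite dimension containing a field, symplectic $K$-theory is homotopy invariant and agrees with $\GW^{[2]}$ in positive degrees \cite[Theorem 1.2, Corollary 1.3]{Sch25}. It suffices to check the first assertion on a field $F$. By \cite{AHW2}, the left side is then $\pi_i|\BSp(F[\Delta^\bullet])|$. The map
\[
|\BSp(F[\Delta^\bullet])|\to|\BSp(F[\Delta^\bullet])^+|\simeq\BSp(F)^+
\]
is a homology equivalence of simply connected spaces, so it is an equivalence.

The odd symmetric $L$-groups of a field vanish. Hence there is an exact sequence
\[
\GW_0^{[-2]}(F)\to K_0(F)\to\GW_0^{[-1]}(F)\to0.
\]
The left group is the Grothendieck--Witt group of skew-symmetric forms, and the left map is the rank, up to sign. Its image is $2\Z$ if $\chr k\neq2$. In characteristic $2$ the form $\langle1\rangle$ is skew-symmetric, so the map is onto.
\end{proof}

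\subsection{Vanishing results}
The following lemma is known; see \cite{Fasel,BOS} for primes invertible in $k$. We include a proof that covers all primes.

\begin{lemma}\label{lem:artin}
If $X$ is affine and $d\geq3$, then $H^i(X,\KM_d/\ell)=0$ for every prime $\ell$ and every $i\geq d-2$.
\end{lemma}

\begin{proof}
Suppose $\ell\ne\chr k$, and consider the Bloch--Ogus spectral sequence \cite{BO}
\[
E_2^{i,q}=H^i(X,\mathcal H^q(\Z/\ell))\Longrightarrow\Het^{i+q}(X,\Z/\ell).
\]
It is concentrated in the range $i\leq q\leq d$, and $\mathcal H^d(\Z/\ell)\cong\KM_d/\ell$. For $i\geq d-2$, no nonzero differential enters or leaves $E_r^{i,d}$. The abutment vanishes in degrees greater than $d$ because $X$ is affine. So $E_2^{i,d}=0$.

Suppose $\ell=p=\chr k$. Then $\KM_d/p$ is the kernel of $1-C\colon\Omega^d_X\to\Omega^d_X$, where $C$ is the Cartier operator \cite{BK,GL}. We claim that $1-C$ is surjective on $\Omega^d(U)$ for each affine open $U\subset X$. Granting this, $\Omega_X^d\to\Omega_X^d$ is an acyclic Zariski resolution of $\KM_d/p$ that is surjective on global sections. So $H^i(X,\KM_d/p)=0$ for all $i\geq1$.

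To prove the claim we use the degree estimate of \cite{Anderson}. Choose generators $x_1,\dots,x_s$ of the algebra $\cO(U)$ and finitely many generators $\omega_j$ of the module $\Omega^d(U)$. Let $W_r$ be the $k$-span of the forms $x^\alpha\omega_j$ with $|\alpha|\leq r$. Choose $c$ such that $C(x^\alpha\omega_j)\in W_c$ whenever all $\alpha_i<p$. From $C(g^p\omega)=gC(\omega)$ we get $C(W_r)\subset W_{\lfloor r/p\rfloor+c}$, so $C$ preserves $W_r$ for large $r$. A finite-dimensional $k$-vector space with a $p^{-1}$-linear endomorphism $C$ is the sum of a subspace on which $C$ is nilpotent and a subspace with a basis of fixed vectors. The map $1-C$ is surjective on both, since $k$ is algebraically closed.
\end{proof}

\begin{proposition}\label{prop:vanish}
Suppose that $X$ is affine and $d\geq3$. Let $\bA$ be a strictly $\A^1$-invariant sheaf with an arbitrary $\Gm$-action, and suppose that $\bA_{-d}(k)$ is a torsion group.
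\begin{enumerate}
\item We have $H^d(X,\bA(\cL))=0$.
\item If there is an epimorphism $\KMW_d\to\bA$, then $H^{d-1}(X,\bA(\cL))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a\in\bA_{-d}(k)$ have order $N$. The map
\[
(t,u_1,\dots,u_d)\longmapsto t\cdot f_a([u_1]\cdots[u_d])-f_a([u_1]\cdots[u_d])
\]
from $\Gm^{d+1}$ to $\bA$ is killed by $N$, and it vanishes when some coordinate equals $1$. By \eqref{eq:free} it factors through $\KMW_{d+1}/N$, so it is zero on $X_{\mathrm{Nis}}$ by \eqref{eq:small}. Symbols generate $\KMW_d$ at generic points. It follows that, on $X_{\mathrm{Nis}}$, the group $\Gm$ acts trivially on the image of $f_a$. Thus $f_a$ glues to a morphism
\[
f_a^{\cL}\colon(\KM_d/N)|_X=(\KMW_d/N)|_X\longrightarrow\bA(\cL).
\]

By \eqref{eq:RS}, the group $H^d(X,\bA(\cL))$ is generated by classes of elements $a\in\bA_{-d}(k)$ placed at closed points $x$. Such a class is the image under $f_a^{\cL}$ of the class of $x$ in $H^d(X,\KM_d/N)=\CH^d(X)/N$. This group is zero by Lemma \ref{lem:artin}, which proves (1).

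In (2), the epimorphism is $f_a$ for some $a$. The first paragraph shows that $\bA(\cL)\cong\bA|_X$, so we may forget the action. We use induction on the order $N$ of $a$. If $N=1$, then $\bA=0$. Otherwise let $\ell$ be a prime dividing $N$. The sheaf $\ell\bA$ is the image of $f_{\ell a}$, so $H^{d-1}(X,\ell\bA)=0$ by induction. Let $\mathbf D$ be the kernel of the epimorphism $\KMW_d/\ell\to\bA/\ell$. In the exact sequence
\[
H^{d-1}(X,\KM_d/\ell)\to H^{d-1}(X,\bA/\ell)\to H^d(X,\mathbf D),
\]
the left group vanishes by Lemma \ref{lem:artin} and the right group by (1). Hence $H^{d-1}(X,\bA)=0$.
\end{proof}

\section{The Postnikov tower for oriented bundles}\label{sec:tower}

We first set up the tower for a smooth affine variety $X$ of any dimension, with a line bundle $\cL$. For an $X$-scheme $U$, let $\mathcal B(U)$ be the groupoid of bundles $\cE$ of rank $2$ over $U$ with an isomorphism $\det\cE\cong\cL_U$. It is pointed by $\cO\oplus\cL$. For $U$ affine and \'etale over $X$, put
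\[
\cM(U)=|\mathcal B(U\times\Delta^\bullet)|.
\]
The Picard groupoid of $U\times\Delta^n$ does not depend on $n$. By affine representability \cite[Theorems 5.1.3 and 5.2.3]{AHW1}, the space $\cM(U)$ is therefore the fiber over $\cL_U$ of the map of motivic mapping spaces
\[
\mathrm{Map}(U,\BGL_2)\to\mathrm{Map}(U,\mathrm B\Gm).
\]
So $\cM$ is a sheaf of pointed spaces on $X_{\mathrm{Nis}}$. Vector bundles and units on $X\times\A^1$ are extended from $X$, so $\pi_0\cM(X)=\V_2^{\cL}(X)$.

A trivialization of $\cL$ identifies $\cM$ with the restriction of the motivic space $\BSL_2$. A change of trivialization acts by conjugation by a matrix $\mathrm{diag}(1,t)$. Put
\[
\bpi_i=\pi_i^{\A^1}(\BSL_2)=\pi_{i-1}^{\A^1}(\A^2\setminus0),
\]
with the resulting $\Gm$-action. Then $\cM$ is simply connected, with homotopy sheaves $\bpi_i(\cL)$. Its Postnikov sections $\cM_n=\tau_{\leq n}\cM$ fit into fiber sequences
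\begin{equation}\label{eq:post}
\cM_n\to\cM_{n-1}\to K(\bpi_n(\cL),n+1),
\end{equation}
and $\pi_0\cM(X)=\pi_0\cM_n(X)$ for $n\geq\dim X$. The map $\pi_0\cM_n(X)\to\pi_0\cM_{n-1}(X)$ is surjective if $H^{n+1}(X,\bpi_n(\cL))=0$, and injective if $H^n(X,\bpi_n(\cL))=0$.

The following consequence of \cite{AFH22} is also used in \cite{BOS}.

\begin{lemma}\label{lem:torsion}
The group $(\bpi_i)_{-j}(k)$ is torsion for $i\geq2$ and $j\geq3$.
\end{lemma}

\begin{proof}
Over any field that is not formally real, the fundamental class $\SL_2\to K(\Z(2),3)$ induces isomorphisms on rationalized $\A^1$-homotopy sheaves \cite[Theorem 5.3.3]{AFH22}. So $\bpi_i\otimes\Q$ is a cohomology sheaf of $\Q(2)$. Its $j$-fold contraction is a motivic cohomology sheaf of weight $2-j<0$, and is therefore zero.
\end{proof}

For the rest of this section, $\dim X=4$. We prove the following statements.
\begin{enumerate}
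\item[(Stage 1)] We have $\pi_0\cM_2(X)=\CHW^2(X,\cL)$ (Section \ref{sec:stage1}).
\item[(Stage 2)] The map $\pi_0\cM_3(X)\to\pi_0\cM_2(X)$ is bijective (Section \ref{sec:stage2}).
\item[(Stage 3)] The map $\pi_0\cM_4(X)\to\pi_0\cM_3(X)$ is bijective (Section \ref{sec:stage3}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
As in \cite[Proposition 6.3]{AF14} and \cite{BOS}, the Euler class is the map $\V_2^{\cL}(X)=\pi_0\cM_4(X)\to\pi_0\cM_2(X)$. It is bijective by Stages 2 and 3.
\end{proof}

\subsection{The first stage}\label{sec:stage1}
Morel's computation \cite[Theorem 6.40]{Morel} gives $\bpi_2=\KMW_2$. Conjugation by $\mathrm{diag}(1,t)$ changes the first row $(a,b)$ of a matrix in $\SL_2$ to $(a,t^{-1}b)$. This self-map of $\A^2\setminus0$ has degree $\langle t\rangle$. So the action on $\bpi_2$ is that of Section \ref{sec:MW}, and $\cM_2=K(\KMW_2(\cL),2)$. This proves Stage 1. We record two standard properties of $e$.

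\begin{lemma}\label{lem:euler}
For a suitable choice of sign in the identification $\bpi_2=\KMW_2$, the image of $e(\cE,\varphi)$ in $\CH^2(X)$ is $c_2(\cE)$. For $u\in\cO(X)^\times$, we have $e(\cE,u\varphi)=\langle u\rangle e(\cE,\varphi)$.
\end{lemma}

\begin{proof}
The universal second Chern class gives a map $\cM\to K(\KM_2,2)$. It can be pointed, since $c_2(\cO\oplus\cL)=0$. It is then determined by the induced morphism $\KMW_2(\cL)\to\KM_2$. Locally, this morphism corresponds to $c_2$ under
\[
\CH^2(\BSL_2)=\Hom(\KMW_2,\KM_2)=\Z.
\]
Since $c_2$ generates the left group, the morphism is the projection up to sign.

The automorphism $\varphi\mapsto u\varphi$ of $\cM$ becomes pointed by means of the automorphism $\mathrm{diag}(1,u)$ of $\cO\oplus\cL$. It then acts on $\bpi_2(\cL)$ by $\langle u\rangle$, which proves the second assertion.
\end{proof}

\subsection{The second stage}\label{sec:stage2}

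\subsubsection{Reduction to symplectic $K$-theory}
We have $\BSL_2=\BSp_2$, and there are fiber sequences $\A^{2n}\setminus0\to\BSp_{2n-2}\to\BSp_{2n}$ \cite{AHW2}. The first nonzero homotopy sheaf of $\A^{2n}\setminus0$ is $\KMW_{2n}$, in degree $2n-1$. As in \cite{AF14}, it follows that $\bpi_2\cong\pi_2^{\A^1}(\BSp)$ and that there is an exact sequence
\begin{equation}\label{eq:T}
0\to\bT\to\bpi_3\to\pi_3^{\A^1}(\BSp)\to0
\end{equation}
in which $\bT$ is a quotient of $\KMW_4$. The sequence is $\Gm$-equivariant, where $t$ acts on $\BSp$ by conjugation by $\mathrm{diag}(1,t,1,t,\dots)$.

Lemma \ref{lem:torsion} and Proposition \ref{prop:vanish} give
\begin{equation}\label{eq:Tvanish}
H^3(X,\bT(\cL))=H^4(X,\bT(\cL))=0.
\end{equation}
By Lemma \ref{lem:KSp}, the fourth contraction of $\pi_3^{\A^1}(\BSp)$ is zero. So $H^4(X,\bpi_3(\cL))=0$, and the map in Stage 2 is surjective. If $\chr k=2$, the third contraction is zero as well. Then $H^3(X,\bpi_3(\cL))=0$, and Stage 2 is proved in that case.

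It remains to prove injectivity when $\chr k\ne2$. We assume this until the end of Section \ref{sec:stage2}.

\subsubsection{Two maps out of the Moore spectrum}
Let $\one$ be the motivic sphere spectrum, and consider the cofiber sequence
\[
\one\xrightarrow{\ 2\ }\one\longrightarrow\one/2\xrightarrow{\ \delta\ }\Sigma^{1,0}\one.
\]
By Morel's theorems, $\bpi_{p,q}\one=0$ for $p<q$ and $\bpi_{-n,-n}\one=\KMW_n$. Since $-1$ is a square in $k$, we have $2\eta=0$. Choose an extension of $\eta$ to a map $\Sigma^{1,1}\one/2\to\one$, and let
\[
\theta\colon\Sigma^{1,1}\one/2\to\KQ
\]
be its composite with the unit. We consider the maps
\[
a=\eta\theta\colon\Sigma^{2,2}\one/2\to\KQ,\qquad b\colon\one/2\to\mathrm H\Z/2,
\]
where $b$ is induced by the unit of the motivic Eilenberg--Mac Lane spectrum. The next lemma is a form of the well-known relation between $\tau\eta$ and the topological Hopf map.

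\begin{lemma}\label{lem:moore}
For every field extension $F/k$, the homomorphisms
\begin{align*}
a_*&\colon\bpi_{0,-1}(\one/2)(F)\to\bpi_{2,1}\KQ(F)=\Z/2,\\
b_*&\colon\bpi_{0,-1}(\one/2)(F)\to\Hmot^0(F,\Z/2(1))=\Z/2
\end{align*}
are equal.
\end{lemma}

\begin{proof}
Neither target changes under field extension. So we may assume that $F$ is algebraically closed, and work with motivic spectra over $F$. Let $w\in\pi_{0,-1}(\one/2)$. Then $\delta w$ is a $2$-torsion element of $\pi_{-1,-1}\one=\KMW_1(F)=F^\times$, so $\delta w=[\varepsilon]$ with $\varepsilon=\pm1$. The Bockstein $\Hmot^0(F,\Z/2(1))\to F^\times$ is injective and sends $b_*w$ to $\varepsilon$. Thus $b_*w\ne0$ if and only if $\varepsilon=-1$.

We have $\pi_{1,1}\KGL=0$ and $\pi_{2,1}\KGL=\Z\beta$, where $\beta$ is the Bott element. So $[\Sigma^{1,1}\one/2,\KGL]$ has order $2$ and is generated by $\beta\delta$. We claim that $f\theta=\beta\delta$. Otherwise $f\theta=0$, and by \eqref{eq:wood} we can write $\theta=\eta\theta'$ with $\theta'\colon\Sigma^{1,1}\one/2\to\Sigma^{1,1}\KQ$. The restriction of $\theta'$ to the bottom cell is a $2$-torsion element of $\pi_{0,0}\KQ=\Z$, hence zero. So the restriction of $\theta$ to the bottom cell is zero. But this restriction is $\eta\cdot1$, the generator of $\pi_{1,1}\KQ=W(F)=\Z/2$. This proves the claim.

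It follows that $f\theta w=\beta[\varepsilon]$, which is the element $\varepsilon$ of $\pi_{1,0}\KGL=K_1(F)$. The map $f$ identifies $\pi_{1,0}\KQ=\GW_1^{[0]}(F)$ with $\{\pm1\}\subset K_1(F)$. So $\theta w\neq0$ if and only if $\varepsilon=-1$.

Finally, $f\colon\pi_{2,1}\KQ\to\pi_{2,1}\KGL$ is a homomorphism $\Z/2\to\Z$, hence zero. By \eqref{eq:wood}, the map $\eta\colon\pi_{1,0}\KQ\to\pi_{2,1}\KQ$ is onto. Both groups have order $2$, so it is bijective. Thus $a_*w\ne0$ if and only if $\varepsilon=-1$.
\end{proof}

\subsubsection{A comparison of differentials}
For a motivic spectrum $E$ over $k$, define a sheaf of spectra on $X_{\mathrm{Nis}}$ by
\[
E^{\cL}(U)=\mathrm{map}(\mathrm{Th}(\cL_U),\Sigma^{2,1}E),
\]
where $\mathrm{Th}$ denotes the Thom space. A local trivialization of $\cL$ identifies the homotopy sheaf $\pi_iE^{\cL}$ with $\bpi_{i,0}E$, naturally in $E$. The latter sheaf is strictly $\A^1$-invariant, and its $j$-fold contraction is $\bpi_{i+j,j}E$. The truncation $\tau_{[2,3]}E^{\cL}$ gives an exact sequence, natural in $E$,
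\begin{equation}\label{eq:d}
H^1(X,\pi_2E^{\cL})\xrightarrow{d_E}H^3(X,\pi_3E^{\cL})\to\pi_0\bigl((\tau_{[2,3]}E^{\cL})(X)\bigr)\to H^2(X,\pi_2E^{\cL}).
\end{equation}
We apply this to the spectra
\[
G=\Sigma^{4,2}\KQ\ \xleftarrow{\ a\ }\ A=\Sigma^{6,4}\one/2\ \xrightarrow{\ b\ }\ B=\Sigma^{6,4}\mathrm H\Z/2.
\]
D\'evissage along the zero section of $\cL$ (see \cite{CHN}) identifies $G^{\cL}$ with $\GW^{[2]}(-,\cL)$.

\begin{proposition}\label{prop:key}
The homomorphism $d_G$ is surjective.
\end{proposition}

\begin{proof}
We begin with $B$. The Thom isomorphism identifies $B^{\cL}$ with $\Z/2(4)[6]$. By \cite{Voe}, we have $\Z/2(4)=\tau^{\leq4}R\epsilon_*\mu_2^{\otimes4}$, where $\epsilon$ is the morphism from the \'etale site to the Nisnevich site. The truncation has no effect on $X_{\mathrm{Nis}}$, because $\dim X=4$. Hence $\pi_iB^{\cL}=0$ for $i<2$, and
\[
\pi_2B^{\cL}=\kk_4,\qquad\pi_3B^{\cL}\cong\kk_3,\qquad\pi_0(B^{\cL}(X))=\Het^6(X,\mu_2^{\otimes4})=0.
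\]
The last group surjects onto $\pi_0((\tau_{[2,3]}B^{\cL})(X))$, since $X_{\mathrm{Nis}}$ has cohomological dimension at most $4$. By \eqref{eq:d}, the map
\[
d_B\colon H^1(X,\kk_4)\to H^3(X,\kk_3)=\Ch^3(X)
\]
is surjective.

The morphism $\pi_2A^{\cL}\to\pi_2B^{\cL}$ is locally the projection $\KMW_4/2\to\kk_4$. By \eqref{eq:small}, it is an isomorphism on $X_{\mathrm{Nis}}$.

Next we compare Rost--Schmid complexes in degree $3$. Let $Z^3$ be the group of cycles of codimension $3$ on $X$. For $E=B$ and for $E=G$, the third contraction of $\bpi_{3,0}E$ is the constant sheaf $\Z/2$. So
\[
C^3(X,\pi_3E^{\cL})=Z^3/2,\qquad C^4(X,\pi_3E^{\cL})=0.
\]
The identification involves no choices, as $\Z/2$ has no nontrivial automorphism. We get surjections $q_E\colon Z^3/2\to H^3(X,\pi_3E^{\cL})$, and $q_B$ is the usual map to $\Ch^3(X)$.

By Lemma \ref{lem:KSp}, the hyperbolic map from the Quillen $K$-theory sheaf $\mathbf K_3$ to $\pi_3G^{\cL}$ induces the reduction $Z^3\to Z^3/2$ in degree $3$ of these complexes. Since $H^3(X,\mathbf K_3)=\CH^3(X)$, it follows that $q_G=q\circ q_B$ for a surjection
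\[
q\colon\Ch^3(X)\to H^3(X,\pi_3G^{\cL});
\]
compare \cite[Proposition 4.16]{AF14}.

Now let $z\in H^1(X,\pi_2A^{\cL})$, and represent $d_A(z)$ by a cocycle
\[
w\in C^3(X,\pi_3A^{\cL})\cong\bigoplus_{x\in X^{(3)}}\bpi_{0,-1}(\one/2)(k(x)).
\]
By Lemma \ref{lem:moore}, the cochains $a_*w$ and $b_*w$ are the same element of $Z^3/2$. Naturality of \eqref{eq:d} gives
\[
d_G(a_*z)=q_G(a_*w)=q(q_B(b_*w))=q(d_B(b_*z)).
\]
The maps $q$, $d_B$ and $z\mapsto b_*z$ are all surjective. Hence so is $d_G$.
\end{proof}

\subsubsection{Conclusion of the second stage}
An isomorphism $\det\cE\cong\cL$ is the same as a non-degenerate alternating form on $\cE$ with values in $\cL$. Taking the class of this form and subtracting that of $\cO\oplus\cL$ gives a pointed map $\mathcal B\to\Omega^\infty\GW^{[2]}(-,\cL)$. By homotopy invariance, it induces a pointed map $\cM\to\Omega^\infty G^{\cL}$. Where $\cL$ is trivialized, this is the composite $\BSp_2\to\BSp\to\Omega^\infty\GW^{[2]}$.

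Since $\cM$ is simply connected, the map lifts to $\Omega^\infty\tau_{\geq2}G^{\cL}$. By \eqref{eq:T} and Lemma \ref{lem:KSp}, it is an isomorphism on $\pi_2$, and on $\pi_3$ it is an epimorphism with kernel $\bT(\cL)$. So the Postnikov map factors as
\[
\cM_3\longrightarrow\Omega^\infty\tau_{[2,3]}G^{\cL}\longrightarrow\cM_2.
\]
The first map has simply connected target and fiber $K(\bT(\cL),3)$, so it is a principal fibration. By \eqref{eq:Tvanish}, it is injective on $\pi_0$ of global sections. On $\pi_0$ of global sections, the second map is the last homomorphism in \eqref{eq:d}. Its kernel is $\coker d_G$, which is zero by Proposition \ref{prop:key}. This completes the proof of Stage 2.

\subsection{The third stage}\label{sec:stage3}
By Lemma \ref{lem:torsion} and Proposition \ref{prop:vanish}(1), we have $H^4(X,\bpi_4(\cL))=0$. The group $H^5(X,\bpi_4(\cL))$ vanishes because $\dim X=4$. Stage 3 now follows from \eqref{eq:post}.

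\section{The fibers of the Chern class map}

In this section $X$ is a smooth affine fourfold, and $k$ has any characteristic.

\subsection{Forgetting the orientation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\cL$ with $c_1(\cL)=c_1$. Let $P\subset\CHW^2(X,\cL)$ be the preimage of $c_2\in\CH^2(X)$. Two $\cL$-orientations of a bundle differ by a unit. By Theorem \ref{thm:euler} and Lemma \ref{lem:euler}, the fiber of \eqref{eq:chern} over $(c_1,c_2)$ is therefore the orbit set $P/\cO(X)^\times$, where $u$ acts by multiplication by $\langle u\rangle$.

By \eqref{eq:small} and Lemma \ref{lem:artin}, the sheaf $\I^4(\cL)=\kk_4$ has no cohomology in degrees $\geq2$. So
\[
H^i(X,\I^3(\cL))\cong H^i(X,\kk_3)\qquad(i=2,3),
\]
as was observed in \cite{BOS} for $i=2$ and $\chr k\neq2$. Using \eqref{eq:MW} and Lemma \ref{lem:Phi}(1), we obtain an exact sequence
\[
H^1(X,\KM_2)\xrightarrow{\Phi+c_1}H^2(X,\kk_3)\xrightarrow{\,j\,}\CHW^2(X,\cL)\to\CH^2(X)\xrightarrow{\Phi+c_1}\Ch^3(X).
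\]
Thus $P$ is non-empty if and only if $\Phi(c_2)+c_1c_2=0$. In that case $P$ is a torsor under the cokernel of the first map.

The endomorphism $\langle u\rangle-1$ of $\KMW_2(\cL)$ takes values in $\I^3(\cL)$. Its composite with $\I^3(\cL)\to\kk_3$ is the projection to $\kk_2$ followed by multiplication by $\{u\}$. Hence
\[
\langle u\rangle y=y+j(\{u\}c_2)\qquad\text{for all }y\in P.
\]
So the units act on $P$ by translation through the subgroup $c_2\cdot\cO(X)^\times$. By \eqref{eq:mot}, the orbit set is a torsor under $\Gamma_X(c_1,c_2)$.
\end{proof}

\subsection{Criteria for finiteness and uniqueness}
We need two standard facts about cycles. Let $W$ be a smooth variety of dimension $d$ and let $Z\subset W$ be closed. For $m\geq0$, the complexes \eqref{eq:RS} give an exact sequence
\begin{equation}\label{eq:loc}
H^{n-1}(W,\KM_n/m)\to H^{n-1}(W\setminus Z,\KM_n/m)\to\CH_{d-n}(Z)/m\to\CH^n(W)/m.
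\end{equation}
Second, if $Z$ is of finite type over $k$ and $\dim Z\leq r$, then
\begin{equation}\label{eq:NS}
\CH_{r-1}(Z)/m\ \text{ is finite for all }m\geq1.
\end{equation}
Indeed, removing a closed subset of dimension less than $r$ divides $\CH_{r-1}$ by a finitely generated subgroup. So we may assume that $Z$ is a normal projective variety. Its group of Weil divisors modulo algebraic equivalence is finitely generated, and the algebraically trivial classes form a divisible group.

\begin{lemma}\label{lem:finite}
The groups $\cO(X)^\times/2$ and $\Hmot^3(X,\Z(2))/2$ are finite.
\end{lemma}

\begin{proof}
The first assertion holds because $\cO(X)^\times/k^\times$ is finitely generated. Put $M=\Hmot^3(X,\Z(2))$. If $\chr k\ne2$, then by \cite{Voe}
\[
M/2\subset\Hmot^3(X,\Z/2(2))\subset\Het^3(X,\mu_2^{\otimes2}),
\]
and the last group is finite.

Suppose $\chr k=2$, and put $\nu_r=W_r\Omega^2_{\log}$. By \cite{GL}, we have $\nu_r=\KM_2/2^r$ and $\Z/2^r(2)=\nu_r[-2]$. So $M/2^r$ embeds in $H^1(X,\nu_r)$, and $M[2]$ is a quotient of $H^0(X,\nu_1)$. By \cite{dJ}, there is a generically \'etale alteration $g\colon X'\to X$ with $X'=W\setminus D$, where $W$ is smooth and projective and $D$ is a strict normal crossings divisor.

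We first show that $M[2]$ is finite. A section of $\nu_1$ is generically a sum of forms $d\log u\wedge d\log v$. So $g^*$ embeds $H^0(X,\nu_1)$ in the finite-dimensional space $H^0(W,\Omega^2(\log D))$. The image consists of closed forms fixed by the Cartier operator. Applying that operator to a shortest linear relation shows that such forms are linearly independent over $k$ if they are so over $\mathbb F_2$. Hence $H^0(X,\nu_1)$ is finite. It follows that $M[2^s]$ is finite for every $s$.

By \cite[IV.3]{IR}, each group $N^i=\varprojlim_r\Het^i(W,\nu_r)$ is an extension of a finitely generated $\Z_2$-module by a group of finite exponent. There are exact sequences
\[
0\to N^1/2^r\to\Het^1(W,\nu_r)\to N^2[2^r]\to0;
\]
see also \cite{CSS}. So there is an integer $t$, independent of $r$, such that $2^t\Het^1(W,\nu_r)$ is finite. The group $H^1(W,\nu_r)$ embeds in $\Het^1(W,\nu_r)$. By \eqref{eq:loc} and \eqref{eq:NS}, its image in $H^1(X',\nu_r)$ has finite index. So $2^tH^1(X',\nu_r)$ is finite. Since $g_*g^*=\deg g$, there is an integer $s$ such that $2^sH^1(X,\nu_r)$ is finite for all $r$.

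Taking $r=s+1$ shows that $2^sM/2^{s+1}M$ is finite. The exact sequence
\[
M[2^s]\to M/2M\xrightarrow{\ 2^s\ }2^sM/2^{s+1}M
\]
now shows that $M/2M$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By Lemma \ref{lem:finite}, each $\Gamma_X(c_1,c_2)$ is the quotient of $\Hmot^5(X,\Z/2(3))$ by a finite subgroup. This gives (1). Every pair $(c,0)$ is realized by a bundle $\cO\oplus\cL$, and $\Gamma_X(c,c_2)$ is a quotient of $\Gamma_X(c,0)=\coker(\Phi+c)$. This gives (2).
\end{proof}

\section{Examples}\label{sec:examples}

We evaluate the groups $\Gamma_X$ for hypersurface complements and for products with $\Gm$. We then show that Theorem \ref{thm:euler} fails in dimension $5$. The letter $h$ denotes a hyperplane class.

\subsection{Rank $2$ vector bundles on hypersurface complements}

\begin{example}[Complements in $\PP^4$]
Let $D\subset\PP^4$ be a smooth hypersurface of any degree $d$, and let $X=\PP^4\setminus D$. Put
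\[
N=\ker\bigl(\deg\colon\CH_1(D)/2\to\Z/2\bigr).
\]
Since $\Pic D=\Z h$, the groups $\CH^1(X)$ and $\CH^2(X)$ are cyclic of order $d$. We have $H^{n-1}(\PP^4,\KM_n/m)=k^\times/m$ for $n=2,3$. So \eqref{eq:loc} shows that $H^2(X,\kk_3)=N$ and that $H^1(X,\KM_2)$ is divisible. The group $\cO(X)^\times=k^\times$ is divisible too. Hence every non-empty fiber of \eqref{eq:chern} is a torsor under $N$.

If $D$ contains a curve of odd degree, then $\Ch^3(X)=0$, and there are $d^2|N|$ bundles of rank $2$. This extends to all degrees the count made in \cite{BOS} for $d\leq4$ over $\C$. If $D$ contains no such curve, then $d$ is even and $\Ch^3(X)=\Z/2$ is generated by $h^3$. Theorem \ref{thm:main} applied to $\cO(1)^{\oplus2}$ gives $\Phi(h^2)=0$. So $(ah,bh^2)$ is realized exactly when $ab$ is even, and there are $\frac34d^2|N|$ bundles.
\end{example}

Now let $Z\subset\A^n$ be a hypersurface, with $n\geq4$, and let $X=\A^n\setminus Z$. Then $\CH^i(X)=0$ for $i>0$, and \eqref{eq:loc} gives
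\begin{equation}\label{eq:affine}
H^1(X,\KM_2)=\CH_{n-2}(Z),\qquad H^{n-2}(X,\KM_{n-1}/\ell)=\CH_1(Z)/\ell
\end{equation}
for each prime $\ell$. For $n=4$, Theorem \ref{thm:main} becomes a bijection
\begin{equation}\label{eq:A4}
\V_2(\A^4\setminus Z)\cong\coker\bigl(\Phi\colon\CH_2(Z)\to\CH_1(Z)/2\bigr).
\end{equation}

\begin{example}[Complements of cones]\label{ex:cone}
Let $Z$ be the affine cone over a smooth hypersurface $S\subset\PP^{n-1}$. Suppose that $\Pic S=\Z h$ and that $\ell$ divides the degree of every curve on $S$. The $\Gm$-torsor $Z\setminus0\to S$ gives $\CH_{i+1}(Z)=\CH_i(S)/h\,\CH_{i+1}(S)$ for $i\geq0$. Zero-cycle classes of degree zero on $S$ form a divisible group. Therefore
\[
\CH_{n-2}(Z)=0,\qquad\CH_1(Z)/\ell=\Z/\ell.
\]
Take $n=4$, $\ell=2$ and $k=\C$. By the Noether--Lefschetz theorem, the hypotheses hold for the surface defined by a very general form $F$ of even degree at least $4$. By \eqref{eq:A4}, the ring $\C[x_1,\dots,x_4,1/F]$ has exactly two isomorphism classes of projective modules of rank $2$.
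\end{example}

\begin{example}[An infinite fiber]\label{ex:infinite}
B.~Totaro \cite{To16} proved that $\Ch^2(J)$ is infinite for a very general principally polarized complex abelian threefold $J$. By \eqref{eq:NS} and localization, $\Ch^2(Y)$ is infinite for every dense open subset $Y\subset J$. Let $Z=\{f=0\}\subset\A^4$ be a hypersurface birational to $J$. It contains such a $Y$ as an open subset, so $\CH_1(Z)/2$ is infinite. The group $\CH_2(Z)/2$ is finite by \eqref{eq:NS}. By \eqref{eq:A4}, the ring $\C[x_1,\dots,x_4,1/f]$ has infinitely many isomorphism classes of projective modules of rank $2$.
\end{example}

\subsection{Rank $2$ vector bundles on products with $\Gm$}

\begin{proposition}\label{prop:Gm}
Let $Y$ be a smooth affine threefold over $k$, and let $X=Y\times\Gm$, so that $\CH^*(X)=\CH^*(Y)$. Then \eqref{eq:chern} is surjective, and
\[
\Gamma_X(c_1,c_2)\cong\Ch^2(Y)\big/\bigl\langle\, c_2,\ \ y^2+c_1y\ \ (y\in\Ch^1(Y))\,\bigr\rangle.
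\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:artin} gives $\Ch^3(Y)=0$ and $H^2(Y,\kk_3)=0$. The first equality implies surjectivity. Let $t$ be the coordinate on $\Gm$. For all $m\geq0$ we have
\[
H^i(X,\KM_n/m)=H^i(Y,\KM_n/m)\oplus\{t\}\,H^i(Y,\KM_{n-1}/m).
\]
In particular,
\[
H^2(X,\kk_3)=\{t\}\Ch^2(Y),\qquad H^1(X,\KM_2)=H^1(Y,\KM_2)\oplus\{t\}\CH^1(Y),
\]
and $\cO(X)^\times=\cO(Y)^\times\times t^{\Z}$. The relations coming from $H^1(Y,\KM_2)$ and $\cO(Y)^\times$ lie in $H^2(Y,\kk_3)=0$. The unit $t$ gives the relation $\{t\}c_2$. Finally, Lemma \ref{lem:Phi} gives $(\Phi+c_1)(\{t\}y)=\{t\}(y^2+c_1y)$.
\end{proof}

\begin{example}
Let $k=\C$, and let $\bar Y$ be the blow-up of $\PP^3$ in $n-1$ points. Let $D$ be a very general member of a sufficiently high even multiple of an ample class, and put $Y=\bar Y\setminus D$. By the Noether--Lefschetz theorem \cite{RS}, the map $\Pic\bar Y\to\Pic D$ is surjective. So the class in $\bar Y$ of any curve on $D$ is divisible by $2$, and $\Ch^i(Y)=\Ch^i(\bar Y)$ for $i=1,2$.

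The hyperplane class and the exceptional divisors form a basis $y_1,\dots,y_n$ of $\Ch^1(Y)$. Their squares form a basis of $\Ch^2(Y)$, and $y_iy_j=0$ for $i\ne j$. Proposition \ref{prop:Gm} gives
\[
\Gamma_{Y\times\Gm}(y_1+\dots+y_r,\,0)\cong(\Z/2)^r\qquad(0\leq r\leq n).
\]
So fibers of cardinality $1,2,\dots,2^n$ occur over a single fourfold.

For $n=1$, we may take $D\subset\PP^3$ very general of any even degree $d\geq4$. Then $\CH^1(Y)\cong\CH^2(Y)\cong\Z/d$. There are two bundles over $Y\times\Gm$ with Chern classes $(ah,bh^2)$ if $a$ is odd and $b$ is even, and there is one otherwise. Thus the size of a fiber depends on both Chern classes, and there are $5d^2/4$ bundles of rank $2$ in all.
\end{example}

\subsection{A fivefold}
The last example uses a motivic cohomology class modulo $3$ to detect a bundle, as in M.~Wendt's treatment \cite{Wendt} of Mohan Kumar's examples.

\begin{proposition}\label{prop:five}
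Let $F$ be a very general complex form of degree $9^3$ in five variables, and let $X=\A^5\setminus\{F=0\}$. Then $X$ carries a nontrivial oriented bundle of rank $2$ with Euler class zero.
\end{proposition}

\begin{proof}
Let $S\subset\PP^4$ be defined by $F$; then $\Pic S=\Z h$. J.~Koll\'ar's lemma \cite{Kollar}, applied to $(\PP^3,\cO(9))$, shows that $9$ divides $6\deg C$ for every curve $C\subset S$. So Example \ref{ex:cone} applies with $\ell=3$, and \eqref{eq:affine} gives
\[
H^1(X,\KM_2)=0,\qquad H^3(X,\KM_4/3)=\Z/3.
\]

We localize all groups and sheaves of groups at $3$, which kills the sheaves $\I^n$. Then $H^1(X,\bpi_2)_{(3)}=0$. The second contraction of $\pi_3^{\A^1}(\BSp)$ takes the value $\GW_1^{[0]}$ on fields, so it is $2$-torsion. Hence \eqref{eq:T} gives $H^3(X,\bpi_3)_{(3)}=H^3(X,\bT)_{(3)}$. By \cite[Theorem 3 and \S3]{AF14}, there is an epimorphism $\KM_4/3\to\bT_{(3)}$ whose kernel has zero third contraction. Thus $H^3(X,\bpi_3)_{(3)}=\Z/3$.

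Consider the tower \eqref{eq:post} with $\cL=\cO$. The fiber of $\pi_0\cM_3(X)\to\pi_0\cM_2(X)$ over zero is the cokernel of a homomorphism $H^1(X,\bpi_2)\to H^3(X,\bpi_3)$. By the above, it has more than one element. Each of its elements lifts to $\pi_0\cM(X)$. Indeed, the only obstruction lies in $H^5(X,\bpi_4)$, which vanishes by Lemma \ref{lem:torsion} and Proposition \ref{prop:vanish}(1).
\end{proof}

\end{document}
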